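\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,tabularx}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\vep}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Lspec}{\mathfrak L}
\newcommand{\Mspec}{\mathfrak M}

\title[Hall rays]{Hall Rays for Surfaces of Variable Negative Curvature and for Translation Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

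\begin{document}

\begin{abstract}
Parkkonen and Paulin proved that, in dimension at least three, the Lagrange spectrum of a cusp of a finite-volume manifold with curvature at most $-1$ contains a half-line. We study the remaining case of surfaces. We prove that a half-line exists whenever the curvature is pinched and has bounded gradient, with a starting point that depends only on these bounds. We also construct a complete finite-area surface of curvature at most $-1$ whose Markov and Lagrange spectra contain no half-line. Finally, we prove that the Lagrange spectrum of every closed $\SL_2(\R)$-invariant locus of translation surfaces contains a half-line depending only on the stratum. This was previously known for loci containing a Veech surface, with a half-line depending on that surface.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation and background}

A bounded geodesic on the modular surface has an asymptotic height, which is the upper limit of the heights of its excursions into the cusp. Up to a change of variable, these numbers form the classical Lagrange spectrum. Hall \cite{Ha} proved that every large number occurs. A half-line contained in such a spectrum is now called a \emph{Hall ray}.

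The phenomenon is not specific to the modular group. Schmidt and Sheingorn \cite{SS} found a Hall ray in the Markov spectrum of every cusped hyperbolic surface of finite area. Artigiani, Marchese and Ulcigrai \cite{AMU20} did the same for the Lagrange spectrum. In dimension at least three, Parkkonen and Paulin \cite{PP} obtained Hall rays in both spectra, assuming only finite volume and curvature at most $-1$. See \cite{CWZ} for a recent result in higher rank.

This leaves surfaces of variable curvature. As recorded in \cite{MR}, Parkkonen and Paulin expected their theorems to fail there. Moreira and Roma\~na \cite{MR} asked whether they might nevertheless hold. They proved that, for typical metrics and typical observables, the spectra have non-empty interior.

A parallel question arises in Teichm\"uller dynamics. Hubert, Marchese and Ulcigrai \cite{HMU} attached a Lagrange spectrum to each closed $\SL_2(\R)$-invariant locus of translation surfaces. They proved for every locus that the spectrum is closed and that periodic values are dense in it. They obtained a Hall ray only for loci containing a square-tiled surface. The main theorem of \cite{AMU16} extends this to loci containing a Veech surface.

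\subsection{From continued fractions to a selection of branches}

The two questions have the same difficulty. In dimension two, the geodesics making a given excursion of exact height $h$ form a one-parameter family. This one parameter has to keep both the past and the future low. In \cite{Ha,HMU,AMU16,AMU20} this is achieved by a theorem on sums of Cantor sets, which relies on a continued fraction attached to a Fuchsian lattice. No such lattice is available here.

Our method bears some resemblance to that of Rego and Varandas \cite{RV}. To find intervals in the spectra of non-uniformly hyperbolic flows, they replace an explicit Cantor set construction by inducing with bounded distortion. They keep finitely many branches, enough to make the unstable direction almost full, and then combine it with the stable direction. Our selection takes the following form. At each step we keep the branches that do not make a deep excursion. Fewer than half are lost for the future and fewer than half for the past, so some survive for both. Unlike in \cite{RV}, no perturbation is needed afterwards, and we need only the selection of branches, not a Markov structure. One-sided selections of this kind are known from the study of bounded geodesics \cite{KW,PP,Mc10}.

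Two further ingredients are needed. The first is a recurrence argument that converts Markov values into Lagrange values, even in a Teichm\"uller disc without symmetries. The second is a surgery that destroys bounded distortion, and with it the Hall ray.

\subsection{Hall rays on negatively curved surfaces}

Let $M$ be a smooth, complete, connected surface of finite area with curvature $K\le-1$, and let $e$ be a cusp of $M$. Take a minimizing ray $c_e$ going out to $e$ and set
$$\hgt(x)=\lim_{s\to\infty}\big(s-d(x,c_e(s))\big).$$
As in \cite{PP}, we normalize $\hgt$ to vanish on the boundary of the maximal Margulis neighbourhood of $e$. The \emph{Markov} and \emph{Lagrange spectra} are
$$\Mspec(M,e)=\Big\{\sup_{t\in\R}\hgt(c(t))\Big\},\qquad \Lspec(M,e)=\Big\{\limsup_{t\to+\infty}\hgt(c(t))\Big\},$$
where $c$ runs over the complete unit-speed geodesics of $M$.

\begin{maintheorem}\label{A}
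For every $b\ge1$ there is $h_0(b)$ such that, if $-b^2\le K\le-1$ and $|\nabla K|\le b$, then
$$[h_0(b),\infty)\subset\Lspec(M,e)\cap\Mspec(M,e).$$
\end{maintheorem}

There is no genericity assumption, and $h_0(b)$ does not depend on the topology of $M$. Under the hypotheses of \cite{PP} alone, the expectation of Parkkonen and Paulin is correct.

\begin{maintheorem}\label{B}
The once-punctured torus carries a smooth complete metric of finite area with $K\le-1$ for which there is a sequence $h_n\to\infty$ disjoint from $\Mspec(M,e)\cup\Lspec(M,e)$.
\end{maintheorem}

\subsection{Lagrange spectra of translation surfaces}

Let $\mathcal H$ be a stratum of translation surfaces of area one, and let $\sys(X)$ be the length of a shortest saddle connection of $X$. Write $g_t=\operatorname{diag}(e^t,e^{-t})$, and write $r_\theta$ for the rotation by $\theta$. The \emph{Lagrange value} of $X$ is
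$$L(X)=\limsup_{t\to+\infty}\frac{2}{\sys(g_tX)^2}.$$
By Vorobets' identity \cite[Proposition 1.1]{HMU}, this is the value used in \cite{HMU}. An \emph{invariant locus} is a non-empty closed $\SL_2(\R)$-invariant set $\mathcal I\subset\mathcal H$. Its spectrum is $\Lspec(\mathcal I)=\{L(X):X\in\mathcal I\}$.

\begin{maintheorem}\label{C}
For every stratum $\mathcal H$ there is $L_0$ such that $[L_0,\infty)\subset\Lspec(\mathcal I)$ for every invariant locus $\mathcal I\subset\mathcal H$. Moreover, for every $\SL_2(\R)$-invariant probability measure $\mu$ on $\mathcal H$ and $\mu$-almost every $X$,
$$[L_0,\infty)\subset\{L(r_\theta X):0\le\theta<2\pi\}.$$
\end{maintheorem}

\begin{remark}
We do not decide whether the gradient bound in Theorem~\ref{A} can be dropped while pinching is kept. Nor do we decide whether the second assertion of Theorem~\ref{C} holds for every $X$. The constant $L_0$ comes from a compactness argument and is not explicit.
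\end{remark}

\subsection{Applications}

The table compares our results on Lagrange spectra with earlier ones.

\medskip
\begin{center}
\begin{tabularx}{\linewidth}{X X p{2.5cm}}
\hline
\textbf{Setting}&\textbf{Earlier result}&\textbf{This paper}\\
\hline
Hyperbolic surfaces&ray depending on the surface \cite{AMU20}&universal ray\\
Variable curvature, bounded geometry&typically non-empty interior \cite{MR}&ray\\
Surfaces with $K\le-1$&failure expected&counterexample\\
Veech surfaces&ray depending on the surface \cite{AMU16}&uniform ray\\
Loci without Veech surfaces&no ray known&uniform ray\\
\hline
\end{tabularx}
\end{center}

\subsection{Organization of the paper}

Section~\ref{s:pre} lists the known facts that we use. Section~\ref{s:ML} gives the criterion for passing from Markov to Lagrange values. Theorems~\ref{A}, \ref{B} and \ref{C} are proved in Sections~\ref{s:A}, \ref{s:B} and \ref{s:C}. Section~\ref{s:app} treats some specific classes of examples.

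\section{Preliminaries}\label{s:pre}

\subsection{Hadamard surfaces}

Let $D$ be a complete simply connected surface with $K\le-1$. The following are standard consequences of comparison with the hyperbolic plane; see \cite{BH}.
\begin{enumerate}
\item[(G1)] Each side of a triangle, possibly with ideal vertices, lies within distance $1$ of the union of the other two.
\item[(G2)] If $|d(z,w)-d(z',w)|\le1$, then the angles at $z$ and $z'$ of the triangle $zz'w$ tend to $0$ uniformly as $d(z,z')\to\infty$.
\item[(G3)] There are universal constants $R_0,\Delta$ with the following property. If a broken geodesic $z_0z_1z_2\dots$ has edges of length at least $R_0$ and angles at least $\pi/4$, then there are a ray $c$ and times $t_k\uparrow\infty$ with $d(c(t_k),z_k)\le\Delta$.
\end{enumerate}
In (G3), the segments $c[t_k,t_{k+1}]$ and $[z_k,z_{k+1}]$ are at Hausdorff distance at most $\Delta$. Moreover, for each $\eta>0$ there is $m(\eta)$ such that a point of either segment at distance at least $m(\eta)$ from its endpoints is within $\eta$ of the other segment.

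\subsection{Horoballs and heights}

For a horoball $H$, let $\beta_H$ be the Busemann function with $H=\{\beta_H\ge0\}$. We call $\beta_H(z)$ the \emph{depth} of $z$ in $H$. If $-b^2\le K\le-1$, horocycles are $C^2$ curves with geodesic curvature in $[1,b]$ \cite{HI}.

A finite-area quotient $M=\Gamma\backslash D$ with pinched curvature is the union of a compact set and finitely many quotients of horoballs by cyclic parabolic groups \cite{Eb}. The maximal neighbourhood of a cusp $e$ lifts to a $\Gamma$-orbit $\mathcal F_e$ of horoballs with disjoint interiors. The function $\hgt$ lifts to the $1$-Lipschitz function $\sup_{H\in\mathcal F_e}\beta_H$.

\subsection{Teichm\"uller discs}

Let $G=\SL_2(\R)$ act on the upper half-plane $\HH$, of curvature $-1$. For $v=(p,q)$ and $z\in\HH$ put $|v|_z=|p-qz|/\sqrt{\operatorname{Im}z}$, so that $|v|_{gi}=|g^{-1}v|$. For $X\in\mathcal H$ define
$$\sys_X(z)=\min_v|v|_z,\qquad f_X(z)=\log\frac2{\sys_X(z)^2},$$
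where $v$ runs over the holonomy vectors of saddle connections of $X$. The function $f_X(z)$ is continuous in $(X,z)$ and $1$-Lipschitz in $z$, and $f_X\circ g=f_{g^{-1}X}$. The sets $\{X:f_X(i)\le C\}$ are compact. Every ray in $\HH$ is asymptotic to a ray from $i$, so the upper limit of $f_X$ along it equals $\log L(r_\theta X)$ for some $\theta$.

Minimizing $|v|_z^2$ along the geodesic with real endpoints $x<y$ shows that the supremum of $f_X$ on this geodesic is
\begin{equation}\label{eq:Q}
-\log\inf_vQ_{x,y}(v),\qquad\text{where}\quad Q_{x,y}(p,q)=\frac{|p-qx|\,|p-qy|}{y-x}.
\end{equation}

Horizontal lines in $\HH$ correspond to horocycle orbits. The non-divergence theorem of Minsky and Weiss therefore reads as follows.

\begin{theorem}[{\cite[Theorem 6.3]{MW}}]\label{MW}
There are $A_0,\alpha,\rho_0>0$, depending only on $\mathcal H$, with the following property. Let $X\in\mathcal H$, $s>0$, $0<\vep<\rho\le\rho_0$, and let $I$ be a compact interval. If $\max_{x\in I}|v|_{x+is}\ge\rho$ for every holonomy vector $v$ of $X$, then
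$$\big|\{x\in I:\sys_X(x+is)<\vep\}\big|\le A_0(\vep/\rho)^\alpha|I|.$$
\end{theorem}

We also use the fact that every $G$-orbit closure in $\mathcal H$ is the support of a $G$-invariant probability measure \cite[Theorem 2.1]{EMM}.

\subsection{Selection of branches}

Cut a compact interval $I$ into $N\ge6$ equal closed intervals, called its \emph{branches}, and repeat the operation in each branch.

\begin{lemma}\label{select}
Let two properties of these intervals be given, both satisfied by $I$. Suppose that, whenever an interval has both properties, each property fails for at most $N/3$ of its branches. Then uncountably many points of $I$ lie in a nested sequence of intervals, one of each level, having both properties.
\end{lemma}

\begin{proof}
At every step at least $N/3\ge2$ branches have both properties. Each point lies in at most two nested sequences.
\end{proof}

\section{From Markov values to Lagrange values}\label{s:ML}

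Throughout this section $\Gamma$ is a group of isometries of $D$, not necessarily discrete, and $f:D\to\R$ is $1$-Lipschitz. We do not assume that $f$ is invariant.

\begin{definition}\label{rec}
The function $f$ is \emph{$\Gamma$-recurrent with modulus $\Phi$} if the following holds. For every $C>0$, every $z$ with $f(z)<C$, every arc $I$ of length $\pi/2$ of directions at $z$, and every $\vep>0$, there is $\gamma\in\Gamma$ such that
\begin{enumerate}
\item[(R1)] $d(z,\gamma z)>1/\vep$, and $f\le\Phi(C)$ on $[z,\gamma z]$;
\item[(R2)] both $\gamma z$ and $\gamma^{-1}z$ are seen from $z$ in directions belonging to $I$;
\item[(R3)] $|f\circ\gamma-f|<\vep$ on the ball $B(z,1/\vep)$.
\end{enumerate}
\end{definition}

\begin{definition}
An \emph{$(h,C_1)$-line} for a point $z$ is a geodesic line $c$ such that
\begin{enumerate}
\item[(L1)] $\sup f\circ c=h$;
\item[(L2)] $f(c(t))<C_1$ for all large $|t|$;
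\item[(L3)] $f\le h-\Delta-2$ on the ray from $z$ to $c(-\infty)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{crit}
Let $f$ be $\Gamma$-recurrent with modulus $\Phi$. Let $0<C_0\le C_1$, $f(z_0)<C_0$ and
$$h\ge\max\{\Phi(C_1+1),\,C_1+1\}+\Delta.$$
If every point of $Z=\Gamma z_0\cap\{f<C_0\}$ has an $(h,C_1)$-line, then there is a ray along which $\limsup f=h$.
\end{proposition}

\begin{proof}
We build a broken geodesic from $z_0$ in blocks, each of which ends in $Z$. A block runs along a long piece of a line and back. Recurrence supplies a detour at each turning point, so that the path never backtracks.

\medskip\noindent\textbf{Step 1: The $n$-th block.}
Suppose the previous block ended at $z\in Z$, and let $c$ be an $(h,C_1)$-line for $z$. Put $m=m(1/n)+2\Delta$ and $\eta=\min\{1/n,\,C_0-f(z)\}$. Take $T$ so large that the points $a^\pm=c(\pm T)$ satisfy:
\begin{itemize}
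\item the segments $[z,a^-]$ and $[a^-,a^+]$ are longer than $R_0$;
\item $f\le h-\Delta-1$ on $[z,a^-]$;
\item $f<C_1$ on the two end pieces of length $m$ of $[a^-,a^+]$, and $f>h-1/n$ at some point between them.
\end{itemize}
The second condition can be met because $c(-T)$ approaches the ray in (L3).

Let $(y_0,\dots,y_4)=(z,a^-,a^+,a^-,z)$, and let $W$ be the union of the segments $[y_k,y_{k+1}]$. We define $\gamma_0=\mathrm{id},\gamma_1,\dots,\gamma_4\in\Gamma$ with $|f\circ\gamma_{k+1}-f\circ\gamma_k|<\eta/4$ on $W$.

Suppose the path has reached $w=\gamma_ky_k$, with $k\le3$. Then $f(w)<C_1+1$. There is an arc $I$ of length $\pi/2$ at $w$ whose directions make an angle at least $\pi/4$ both with the last edge, if there is one, and with $[w,\gamma_ky_{k+1}]$. Take $\gamma$ from Definition~\ref{rec}, with $\vep$ so small that $d(w,\gamma w)>R_0$ and $|f\circ\gamma-f|<\eta/4$ on $\gamma_kW$. Put $\gamma_{k+1}=\gamma\gamma_k$ and append the two edges
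$$[w,\gamma w]\qquad\text{and}\qquad\gamma_{k+1}[y_k,y_{k+1}].$$
The angle at $w$ is at least $\pi/4$ by (R2). The angle at $\gamma w$ equals the angle at $w$ between $\gamma^{-1}w$ and $\gamma_ky_{k+1}$, so it is also at least $\pi/4$. The block ends at $\gamma_4z$, which lies in $Z$ by the choice of $\eta$.

\medskip\noindent\textbf{Step 2: Heights along the shadowing ray.}
Apply (G3), and consider the piece of the ray corresponding to one edge of the $n$-th block. On the edges $[w,\gamma w]$ and on the copies of $[z,a^-]$ we have $f\le h-\Delta$. Hence $f\le h$ on the corresponding pieces.

Now consider a piece corresponding to a copy of $[a^-,a^+]$. Within distance $m(1/n)$ of its ends we have $f\le C_1+1+\Delta\le h$. Elsewhere it is $1/n$-close to the edge, so $f\le h+2/n$. It also contains a point where $f\ge h-3/n$. Therefore $\limsup f=h$.
\end{proof}

\section{Hall rays under bounded geometry}\label{s:A}

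In this section $D$ satisfies $-b^2\le K\le-1$ and $|\nabla K|\le b$. All constants depend only on $b$.

\subsection{Fans and bounded distortion}

A \emph{fan} is a family of rays $c_\sigma(t)$, $t\ge0$, of one of two kinds. The first kind consists of the rays issuing from a point, parametrized by the angle $\sigma$; here we put $r=t$. The second consists of the positive tangent rays to an oriented horocycle, parametrized by arc length $\sigma$; here we put $r=\sigma+t$. The \emph{source} of the fan is the point or the horoball, respectively.

The rays foliate the complement of the source. In the coordinates $(\sigma,r)$ the metric is $dr^2+J^2d\sigma^2$, where along each ray
$$J''+KJ=0,\qquad J|_{t=0}=0,\qquad J'|_{t=0}\in[1,b].$$
The function $u=J'/J$ satisfies $u'=-K-u^2$. By comparison,
\begin{equation}\label{eq:u}
J\ge\sinh t,\qquad\text{and}\qquad 1\le u\le2b\ \text{ for }t\ge1.
\end{equation}

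The next lemma is the usual distortion estimate for expanding wave fronts. It is the only place where the gradient bound is used.

\begin{lemma}\label{dist}
There is $\Lambda_0$ such that $\Lambda_0^{-1}\le J(z)/J(z')\le\Lambda_0$ whenever $d(z,z')\le1$ and $z$ is at distance at least $5$ from the source.
\end{lemma}

\begin{proof}
Write $z=(\sigma,r_1)$ and $z'=(\sigma',r_1')$, with $\sigma\le\sigma'$ say, and put $W(r)=\int_\sigma^{\sigma'}J(s,r)\,ds$. Along $[z,z']$ we have $t\ge4$, $|r-r_1|\le1$ and $\int J\,|d\sigma|\le1$. By \eqref{eq:u}, it follows that $\sigma'-\sigma\le1$ and $W(r_1)\le e^{2b}$. It is enough to compare $J(\sigma,r_1)$ with $J(\sigma',r_1)$.

Let $r_0$ be the least $r$ for which $t\ge1$ on both rays. At $r_0$ both values of $t$ lie in $[1,2]$, so $J$ and $u$ are bounded above and below there. For $r_0\le r\le r_1$, the points $(\sigma,r)$ and $(\sigma',r)$ are at distance at most $W(r)\le e^{r-r_1}e^{2b}$. By the Riccati equation, $\omega=u(\sigma,\cdot)-u(\sigma',\cdot)$ satisfies $|\omega|'\le-2|\omega|+bW$. Hence
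$$\int_{r_0}^{r_1}|\omega|\,dr\le\tfrac12\big(|\omega(r_0)|+be^{2b}\big).$$
Since $u=\partial_r\log J$, the lemma follows.
\end{proof}

\subsection{Shadows of horoballs}

\begin{lemma}\label{shadow}
There is $\Lambda\ge1$ with the following property. Let $H$ be a horoball at distance at least $10$ from the source. Exactly one ray $c_{\sigma_H}$ of the fan ends at the centre of $H$. Let $s_H<1$ be the value of $1/J$ at the point where this ray enters $H$. Then:
\begin{enumerate}
\item[\rm(a)] if $c_\sigma$ reaches depth $p\ge0$ in $H$, then $|\sigma-\sigma_H|\le\Lambda e^{-p}s_H$;
\item[\rm(b)] $\Lambda^{-1}\le s_HJ\le\Lambda$ at every point where a ray of the fan first meets $H$;
\item[\rm(c)] if $H,H'$ are two such horoballs with disjoint interiors, then $|\sigma_H-\sigma_{H'}|\ge\Lambda^{-1}\min\{s_H,s_{H'}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ be the first point of depth $p$ on $c_\sigma$. Follow the ray from $w$ to the centre of $H$, and let $\theta$ be its angle with $\partial_r$. Initially $\theta\le\pi/2$, and $\dot\theta=-u\sin\theta\le-\sin\theta$. Thus $r$ increases along this ray, $\theta\to0$, and
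$$\int J\,|d\sigma|=\int\sin\theta\le\theta(0)<2.$$
So $\sigma$ has a limit $\sigma_H$. Since $J$ increases with $r$, the level arc of $r$ from $w$ to $w'=(\sigma_H,r(w))$ has length at most $\theta(0)$. The same estimate at later points shows that $c_{\sigma_H}$ ends at the centre of $H$.

Two distinct rays of the fan are not asymptotic. Otherwise the function $W$ in the proof of Lemma~\ref{dist} would be at most $e^{2b}$ for arbitrarily large $r$, contrary to \eqref{eq:u}. This proves uniqueness.

The depth of $w'$ lies in $(p-2,p+2)$. By \eqref{eq:u} and Lemma~\ref{dist}, the function $J$ is at least a constant times $e^p/s_H$ on the arc from $w$ to $w'$. It is comparable to $1/s_H$ there when $p=0$. This gives (a) and (b).

For (c), assume $s_{H'}\le s_H$, and fix $k\ge2$ with $e^k>\Lambda_0$. Let $w$ be the point of $c_{\sigma_{H'}}$ of depth $k$ in $H'$, so that $e^k\le s_{H'}J(w)\le e^{2bk}$. Suppose that $|\sigma_H-\sigma_{H'}|<s_{H'}e^{-2bk}/\Lambda_0$. By Lemma~\ref{dist}, the level arc of $r$ from $w$ to $c_{\sigma_H}$ has length less than $1$. Its endpoint $w'$ is therefore interior to $H'$. But $J(w')\ge e^k/(\Lambda_0s_{H'})>1/s_H$, so $w'$ is also interior to $H$. This is a contradiction.
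\end{proof}

\begin{proposition}\label{twofans}
There is $C_*>0$ with the following property. Consider two fans, possibly equal, and a parameter interval $I$ of length $1/4$. Let $\mathcal F$ be a family of horoballs with disjoint interiors, all at distance at least $10$ from both sources. Then, for uncountably many $\sigma\in I$, both rays with parameter $\sigma$ have depth at most $C_*$ in every $H\in\mathcal F$.
\end{proposition}

\begin{proof}
Take $N=9$ and $\ell_n=9^{-n}/4$. For each fan, say that $H$ has generation $n\ge0$ if $3\Lambda\ell_n<s_H\le3\Lambda\ell_{n-1}$. Call an interval of level $n+1$ admissible for that fan if it is at distance at least $\ell_{n+1}$ from $\sigma_H$ for every $H$ of generation $n$. The interval $I$ itself is declared admissible.

By Lemma~\ref{shadow}(c), the points $\sigma_H$ of generation $n$ are more than $3\ell_n$ apart. So at most one of them affects a given interval of level $n$, and it excludes at most three branches. Lemma~\ref{select} gives uncountably many $\sigma$ with $|\sigma-\sigma_H|\ge s_H/(243\Lambda)$ for both fans and all $H$. By Lemma~\ref{shadow}(a) we may take $C_*=\log(243\Lambda^2)$.
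\end{proof}

\subsection{Proof of Theorem~\ref{A}}

Write $M=\Gamma\backslash D$, and let $f$ be the lift of $\hgt$.

\begin{lemma}\label{recA}
The function $f$ is $\Gamma$-recurrent with modulus $\Phi(C)=C+C_*+12$.
\end{lemma}

\begin{proof}
Condition (R3) is automatic. Let $f(z)<C$. Replace each $H\in\mathcal F_e$ by $\{\beta_H\ge C+10\}$. Add the lifts of very small neighbourhoods of the other cusps, so that all these horoballs are disjoint and at distance at least $10$ from $z$.

Proposition~\ref{twofans} gives uncountably many rays from $z$, with directions interior to $I$, on which $f\le C+C_*+10$. They all project into one compact subset of $M$. Cover that subset by $k$ balls of radius $1/2$. Since $\Gamma$ is countable, we can choose $k+1$ of the rays with endpoints in distinct $\Gamma$-orbits.

By the pigeonhole principle, for two of these rays $c,c'$ there are $T_n\to\infty$ and $\gamma_n\in\Gamma$ with $d(c(T_n),\gamma_nc'(T_n))\le1$. We have $d(z,\gamma_nz)\to\infty$. Otherwise one element of $\Gamma$ would occur infinitely often, and it would send $c'(\infty)$ to $c(\infty)$.

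Consider the triangle with vertices $z$, $\gamma_nz$ and $c(T_n)$. Its side $[\gamma_nz,c(T_n)]$ is within distance $1$ of $\gamma_nc'$, and the angle between them tends to $0$. Now (G1) gives (R1) for large $n$. By (G2), the directions of $\gamma_nz$ and $\gamma_n^{-1}z$ at $z$ converge to those of $c$ and $c'$. This gives (R2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $h\ge h_0(b):=2C_*+\Delta+14$, and fix $H_0\in\mathcal F_e$. The forward and backward tangent rays to the horocycle $\{\beta_{H_0}=h\}$ form two fans, after reversing the parameter of the second. All other horoballs of $\mathcal F_e$ are at distance at least $h$ from their source. Proposition~\ref{twofans} gives a tangent line $c$ whose depth in each of these other horoballs is at most $C_*$. Thus $\sup f\circ c=h$, and $h\in\Mspec(M,e)$.

Put $C_0=C_1=C_*+1$ and $z_0=c(-t)$ with $t$ large. For each $\gamma\in\Gamma$, the line $\gamma c$ is an $(h,C_1)$-line for $\gamma z_0$. Lemma~\ref{recA} and Proposition~\ref{crit} give $h\in\Lspec(M,e)$.
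\end{proof}

\section{A surface without a Hall ray}\label{s:B}

Call a smooth complete metric on the once-punctured torus \emph{tame} if $K\le-1/64$ and the end is a cusp of constant curvature $-1$. We identify this cusp with $\{x+iy:y\ge1\}/w\Z$ for some $w>0$. A tame surface, scaled by $1/8$, satisfies the hypotheses of Section~\ref{s:A} for some $b$. We may therefore use Lemma~\ref{shadow}(b),(c) and the uniqueness of $\sigma_H$, with constants depending on the surface.

We shall cut a tame surface along a convex polygon high in the cusp. The polygon is chosen so that every geodesic tangent to one of its sides goes higher, both in the past and in the future. We then glue in a new cusp in which a nearby curve is a horocycle. Geodesics that meet a corner are not controlled, but a tangent to this horocycle will leave the new cusp through a corner in at most one time direction.

\subsection{Most tangent geodesics go higher}

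Fix a tame surface $N$. Denote by $(\xi,R)$ the geodesic that runs from left to right along the semicircle with centre $\xi\in\R/w\Z$ and radius $R$. Given $h$ and $\vep$, consider those $(\xi,R)$ with $|\log R-h|<\vep$. Let $\mathcal U$ be the set of those for which, in each time direction, the next visit to $\{\log y\ge h-\vep\}$ exists and rises above $\log y=h+\vep$. The set $\mathcal U$ is open.

\begin{lemma}\label{most}
There is $\vep\in(0,1/4)$ such that, for all large $h$ and almost every $R$ with $|\log R-h|<\vep$,
$$|\{\xi:(\xi,R)\in\mathcal U\}|\ge\tfrac34w.$$
\end{lemma}

\begin{proof}
By Poincar\'e recurrence for the Liouville measure, both next visits exist for almost every $(\xi,R)$. Fix $R$, and consider one of the two fans tangent to the horocycle $\{y=R\}$ in a lift $H_0$ of the cusp. Its parameter $\sigma$ is proportional to $\xi$. Below, $H$ and $H'$ denote other lifts of the cusp, and constants depend only on $N$.

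\medskip\noindent\textbf{Step 1: Depth as a function of the parameter.}
Identify $H$ with $\{y\ge1\}$. At a point of $\partial H$, let $\theta$ be the clockwise angle from the upward vertical to the ray of the fan. The verticals converge at rate $1$ and the rays diverge at rate $u$. So, at points where $|\theta|\le\pi/2$,
$$\frac{d\theta}{dx}=1+u\cos\theta,\qquad J\Big|\frac{d\sigma}{dx}\Big|=\cos\theta.$$
Every component of $\{|\theta|\le\pi/2\}$ thus contains a zero of $\theta$. By the uniqueness of $\sigma_H$ there is only one component. Hence $P_H=\sin\theta$ maps the set of $\sigma$ whose rays meet $H$ monotonically onto $[-1,1]$, with $|dP_H/d\sigma|=(1+u\cos\theta)J$. By Lemma~\ref{shadow}(b),
\begin{equation}\label{eq:P}
A^{-1}\le s_H\,|dP_H/d\sigma|\le A
\end{equation}
for a constant $A$. The maximal depth of $c_\sigma$ in $H$ is $-\log|P_H(\sigma)|$.

\medskip\noindent\textbf{Step 2: Disjoint cores.}
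Call $H$ \emph{exposed} if, for some ray, it is the first horoball after $H_0$ in which the depth $h-\vep$ is reached. We claim that for large $h$ the intervals $I_H=\{|P_H|\le e^{-h-1}\}$ of exposed horoballs are disjoint.

Suppose that $I_H\cap I_{H'}\ne\emptyset$, with $H\ne H'$ and $s_{H'}\le s_H$. By \eqref{eq:P} and Lemma~\ref{shadow}(c), we have $s_{H'}=O(e^{-h})s_H$. The interval $\{|P_{H'}|\le e^{-h+\vep}\}$ therefore has length $O(e^{-2h})s_H$. Since it meets $I_H$, it is contained in $\{|P_H|\le e^{-h}\}$. The corresponding rays enter $H$ before $H'$, by Lemma~\ref{shadow}(b) and because $J$ increases along rays. So $H'$ is not exposed, which proves the claim.

\medskip\noindent\textbf{Step 3: Conclusion.}
Suppose the next visit of $c_\sigma$ exists and does not rise above $h+\vep$. Then $e^{-h-\vep}\le|P_H(\sigma)|\le e^{-h+\vep}$ for some exposed $H$. By \eqref{eq:P}, this condition defines a set of measure $O(\vep)|I_H|$. By Step 2 and periodicity, such $\sigma$ form a proportion $O(\vep)$ of a period. Choose $\vep$ so that this proportion is at most $1/8$ for each of the two fans.
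\end{proof}

\subsection{A convex polygon}

From now on $\vep$ is fixed, and $o(1)$ refers to $h\to\infty$. Curves around the cusp are oriented from left to right. Their curvature is counted positively towards the cusp.

\begin{lemma}\label{polygon}
For all large $h$ there is a simple closed curve $\Pi$ around the cusp, contained in $\{|\log y-h|<\vep/2\}$, with the following properties.
\begin{enumerate}
\item[\rm(a)] $\Pi$ consists of finitely many closed arcs of curvature $1/4$, called sides, which meet at vertices with turning angles $\alpha_j>0$.
\item[\rm(b)] All tangents to the sides make an angle $o(1)$ with the horizontal. In particular $\alpha_j=o(1)$.
\item[\rm(c)] Every geodesic positively tangent to a side belongs to $\mathcal U$.
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1: A periodic solution.}
Use $S=R^2/2$ in place of $R$. Let $S_0<S_1$ correspond to $\log R=h\mp\vep/4$, and put $S_2=2S_1-S_0$. By Lemma~\ref{most} there is a smooth function $\chi(\xi,S)$ with values in $[0,1]$, compactly supported in $\mathcal U\cap\{S_0<S<S_1\}$, with $\iint\chi\ge\frac23w(S_1-S_0)$. Set
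$$V(\xi,S)=S-2\int_{-\infty}^S\chi(\xi,s)\,ds,\qquad \mathcal A(S)=\int_0^w\Big(\tfrac12S'(\xi)^2+V(\xi,S(\xi))\Big)d\xi.$$
Minimize $\mathcal A$ over the $w$-periodic $H^1$ functions whose mean $\bar S$ lies in $[S_0,S_2]$. Since $|\partial_SV|\le1$, the functional is coercive and a minimizer exists. For the same reason,
$$\mathcal A(S)\ge w\bar V(\bar S)+\tfrac12\|S'\|_2^2-w^{3/2}\|S'\|_2\ge w\bar V(\bar S)-\tfrac12w^3,$$
where $\bar V$ is the average of $V$ over $\xi$. Both $\bar V(S_0)$ and $\bar V(S_2)$ exceed $\bar V(S_1)$ by at least $(S_1-S_0)/3$, which tends to infinity with $h$. Comparison with the constant function $S_1$ shows that the mean of the minimizer lies in $(S_0,S_2)$. The minimizer is thus a smooth solution of
$$S''=1-2\chi(\xi,S).$$
It follows that $|S'|\le w$, and that the graph of $S$ meets the support of $\chi$. Hence $|\log R-h|<\vep/3$ along the graph when $h$ is large.

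\medskip\noindent\textbf{Step 2: The envelope.}
The envelope of the semicircles $(\xi,R(\xi))$ is the closed curve
$$x=\xi-S',\qquad y=\sqrt{R^2-S'^2}.$$
Here $dx/d\xi=2\chi\ge0$. The semicircle has slope $S'/y=o(1)$ at the point $(x,y)$. Let $\psi=\arcsin(S'/R)$ be its angle with the horizontal. The hyperbolic length and turning of the envelope are
$$ds=\frac{dx}{y\cos\psi}=\frac{2\chi R}{y^2}\,d\xi,\qquad d\tau=d\psi+\frac{dx}y=\frac y{R^2}\,d\xi.$$
So the envelope is convex, with a corner for each interval on which $\chi$ vanishes. Since $y/R=1+o(1)$, we have $d\tau\ge\frac25\,ds$.

\medskip\noindent\textbf{Step 3: Finitely many sides.}
Fix $h$ and take $\eta>0$ small. Choose finitely many vertices on the envelope so that each open arc between consecutive vertices has length and turning at most $\eta$. Replace each arc by the short arc of curvature $1/4$ with the same endpoints.

Let $s$ be the length of an old arc. Up to a factor tending to $1$ as $\eta\to0$, its angle with the chord at an endpoint is $s^{-1}\int_0^s(s-t)\,d\tau(t)\ge s/5$. Up to such a factor, the corresponding angle for the new arc is $s/8$. So the new turning angles are positive.

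Each old open arc has positive length, and hence contains a parameter $\xi$ with $\chi(\xi,S(\xi))>0$. The tangents to the new arc are therefore $O(\eta)$-close to the compact set $\operatorname{supp}\chi\subset\mathcal U$. This gives (c) for small $\eta$.
\end{proof}

\subsection{The surgery}

Choose a smooth function $\nu:[0,\infty)\to(1/5,1]$ such that $\nu(0)=1/4$, $\nu'=\nu^2-1$ near $0$, $\nu'\le\nu^2-1/64$ everywhere, and $\nu=1$ near infinity. This is possible because $1/25>1/64$. Let $F(t)=\exp(-\int_0^t\nu)$. For $\ell>0$, let $E_\ell$ be the cylinder $[0,\infty)\times\R/\ell\Z$ with the metric $dt^2+F(t)^2d\sigma^2$.

The curvature of $E_\ell$ is $\nu'-\nu^2\le-1/64$. It equals $-1$ near the boundary and near infinity, where $E_\ell$ is a hyperbolic cusp. The boundary has geodesic curvature $1/4$.

\begin{proposition}\label{surgery}
Let $N$ be tame and let $\Omega\subset N$ be compact. There are a tame surface $N'$ that agrees with $N$ on $\Omega$, and numbers $\ell>0$ and $0<2\eta<d<1$, with the following properties. The end of $N'$ is the part $\{t\ge d/2\}$ of $E_\ell$. If $t$ is extended by the value $d/2$ to the rest of $N'$, then no complete geodesic of $N'$ has $\sup t\in[d-\eta,d+\eta]$.
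\end{proposition}

\begin{proof}
\noindent\textbf{Step 1: A singular model.}
Take $\Pi$ beyond $\Omega$, and let $\ell$ be its length. Let $N^-$ be the compact part of $N$ bounded by $\Pi$. Glue $E_\ell$ to $N^-$ by arc length. Along each side the two metrics are hyperbolic and the boundary curvatures match, so the result is smooth there. The vertices become cone points of angle $2\pi+\alpha_j$. The resulting surface $\widehat N$ is locally CAT(0).

We claim that, for small $d$, every complete geodesic of $\widehat N$ tangent to $\{t=d\}$ also enters $\{t>d\}$.

Such a geodesic descends to $\{t=0\}$ in both time directions. By rotational symmetry, its two exit points differ in $\sigma$ by a number depending only on $d$. This number is positive and tends to $0$ with $d$, and so does the exit angle. For small $d$, therefore, at least one exit point is not a vertex. Follow the geodesic through that point.

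By Lemma~\ref{polygon}(c) and the openness of $\mathcal U$, it continues as one half of a geodesic of $N$ belonging to $\mathcal U$. By the convexity of $\Pi$, it does not meet $\Pi$ again during the current excursion. It then stays in $N^-$ until its next visit to $\{\log y\ge h-\vep\}$. There it follows a semicircle of radius greater than $e^{h+\vep}$. So it reaches $\Pi$ at an angle at least $\theta_1=\arccos e^{-\vep/2}$ with the horizontal.

At a vertex, the continuation of a geodesic makes an angle at least $\pi$ on both sides, so it is deflected by at most $\alpha_j$. By Lemma~\ref{polygon}(b), for large $h$ the geodesic enters $E_\ell$ at an angle at least $\theta_1/2$ with the boundary, whether or not it meets a vertex. By Clairaut's relation it crosses $\{t=d\}$, provided $F(d)>\cos(\theta_1/2)$. This proves the claim.

\medskip\noindent\textbf{Step 2: Smoothing.}
We smooth the cone points in the usual way, as in \cite{GT}. Near a vertex the metric is $d\rho^2+\lambda^2\sinh^2\!\rho\,d\theta^2$ with $\lambda>1$. Given a small $\delta<d/2$, choose $\rho_*<0$ with $\sinh(\delta/2-\rho_*)=\lambda\sinh(\delta/2)$. Use the warping function $\sinh(\rho-\rho_*)$ for $\rho_*\le\rho\le\delta/2$, and $\lambda\sinh\rho$ for $\rho\ge\delta/2$. This function has a convex corner, which can be rounded while keeping $K\le-1/2$. We obtain a tame surface $N_\delta$ that differs from $\widehat N$ only in finitely many discs of diameter $O(\delta)$.

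Suppose that, for a sequence $\delta\to0$, some geodesic of $N_\delta$ has $\sup t=d$. Passing to a limit of its time translates, we may assume that the supremum is attained at time $0$. The lifts of these geodesics are minimizing, and the universal covers converge to that of $\widehat N$. A subsequence therefore converges to a geodesic of $\widehat N$ that touches $\{t=d\}$ and never goes beyond it. This contradicts Step 1.

Take $N'=N_\delta$ with $\delta$ small. The function $t$ is proper, so the same compactness argument shows that the finite values of $\sup t$ along geodesics of $N'$ form a closed set. This set omits $d$, and hence a neighbourhood of $d$.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}

Start with a hyperbolic once-punctured torus of finite area, and apply Proposition~\ref{surgery} repeatedly. This gives tame surfaces $N_n$ and numbers $d_n,\eta_n$. In the hyperbolic part of the end of $N_n$, choose a circle $\Sigma_n=\{t=t_n\}$ with $t_n>10$ and length less than $\eta_n$. Perform the next surgery at distance at least $10$ beyond $\Sigma_n$.

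The compact parts bounded by the circles $\Sigma_n$ increase to a smooth complete once-punctured torus $M$ with $K\le-1/64$. By the Gauss--Bonnet formula each $N_n$ has area at most $128\pi$, so the same holds for $M$.

The normalization of $\hgt$ plays no role here. Put $k_n=\lim_{s\to\infty}(s-d(\Sigma_n,c_e(s)))$. Since $\Sigma_n$ separates $M$, every $x$ on its compact side satisfies
\begin{equation}\label{eq:ht}
k_n-d(x,\Sigma_n)-\eta_n\le\hgt(x)\le k_n-d(x,\Sigma_n).
\end{equation}
For the same reason $k_{n+1}\ge k_n+d(\Sigma_n,\Sigma_{n+1})$, and so $k_n\to\infty$.

Let $x$ lie between $\Sigma_n$ and $\Sigma_{n+1}$. Go up vertically to the polygon, and then along a meridian of the glued cylinder. Since the height of the polygon varies by less than $\vep$ and $\delta$ is small, this shows that $d(x,\Sigma_{n+1})\le d(\Sigma_n,\Sigma_{n+1})+3$. By \eqref{eq:ht} at level $n+1$, we get $\hgt(x)\ge k_n-4$. Thus $\hgt\ge k_n-4$ everywhere beyond $\Sigma_n$, and $\hgt$ is proper.

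Let $h_n=k_n-t_n+d_n$. The circle $\{t=d_n\}$ lies beyond $\Sigma_{n-1}$, so \eqref{eq:ht} gives $h_n\ge k_{n-1}-4\to\infty$. Suppose a geodesic of $M$ has $\sup\hgt=h_n$. Since $h_n<k_n-4$, it stays on the compact side of $\Sigma_n$, and is therefore a geodesic of $N_n$. On that side $d(x,\Sigma_n)\ge t_n-t(x)$, with equality where $t>d_n/2$. By \eqref{eq:ht}, the geodesic has $\sup t\in[d_n,d_n+\eta_n]$. This contradicts Proposition~\ref{surgery}, so $h_n\notin\Mspec(M,e)$.

Since $\hgt$ is proper, every finite Lagrange value is a Markov value: take a limit of time translates along which the upper limit is approached. So $h_n\notin\Lspec(M,e)$. Scaling lengths by $1/8$ gives $K\le-1$. \qed

\section{Hall rays for translation surfaces}\label{s:C}

We verify the hypotheses of Proposition~\ref{crit} for $D=\HH$, $\Gamma=G$ and $f=f_X$. Constants in this section may depend on the stratum.

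\subsection{Two low rays with one parameter}

The following is a two-sided version of the construction of Kleinbock and Weiss \cite{KW}.

\begin{lemma}\label{tworays}
For all $\rho>0$ and $A\ge1$ there is $\rho'>0$ with the following property. Let $X\in\mathcal H$, let $I$ be a compact interval of length $1$, and let $\varphi:I\to\R$ have all difference quotients in $[1,A]$. Suppose that $\sys_X\ge\rho$ at $x_0+i$ and at $\varphi(x_0)+i$, for some $x_0\in I$. Then, for uncountably many $x\in I$,
$$\sys_X(x+is)\ge\rho'\quad\text{and}\quad\sys_X(\varphi(x)+is)\ge\rho'\qquad\text{for all }0<s\le1.$$
\end{lemma}

\begin{proof}
Choose $\vep<\min\{\rho,\rho_0\}$ with $A_0(\vep/\rho_0)^\alpha\le1/(3A)$. Then choose $N\ge6$ with $\vep\sqrt N/3\ge\rho_0$. Call an interval $I'$ of length $s=N^{-n}$ \emph{good for $\varphi$} if $\sys_X(\varphi(x)+is)\ge\vep$ for some $x\in I'$.

Let $I'$ be good for $\varphi$, and let $y_0=\varphi(x)$ for such an $x$. Every holonomy vector $v=(p,q)$ satisfies $(p-qy_0)^2+q^2s^2\ge\vep^2s$. Hence
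$$\max_{y\in\varphi(I')}|p-qy|\ge\max\{|p-qy_0|,\,|q|s/2\}\ge\vep\sqrt s/3,$$
and so $\max_{y\in\varphi(I')}|v|_{y+is/N}\ge\rho_0$. By Theorem~\ref{MW}, the set of $x\in I'$ with $\sys_X(\varphi(x)+is/N)<\vep$ has measure at most $s/3$. A branch that is not good lies entirely in this set, so there are at most $N/3$ such branches.

The same holds for the identity in place of $\varphi$, and we apply Lemma~\ref{select}. For each resulting $x$, every point of the two vertical rays is within distance $A+\log N$ of a point where $\sys_X\ge\vep$. We may thus take $\rho'=\vep e^{-A/2}N^{-1/2}$.
\end{proof}

\subsection{Recurrence in almost every disc}

In place of the pigeonhole argument of Lemma~\ref{recA}, we use a mass transport argument.

\begin{proposition}\label{recC}
There is a function $\Phi$ such that, for every $G$-invariant probability measure $\mu$ and $\mu$-almost every $X$, the function $f_X$ is $G$-recurrent with modulus $\Phi$.
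\end{proposition}

\begin{proof}
It suffices to treat integer values of $C$.

\medskip\noindent\textbf{Step 1: Many low rays.}
There is $C'=C'(C)$ with the following property. If $f_X(i)<C$, then every arc of length $\pi/16$ at $i$ contains the directions of infinitely many rays on which $f_X\le C'$.

Indeed, after applying an element of a fixed compact subset of $G$, the endpoints of the rays in the arc include $[0,1]$. Apply Lemma~\ref{tworays} with $\varphi=\mathrm{id}$. The vertical rays obtained are at bounded distance from the rays issuing from the base point with the same endpoints.

\medskip\noindent\textbf{Step 2: Almost every surface returns.}
Fix an open set $O\subset\{X:f_X(i)<C\}$, an open arc $I$ of length $\pi/8$ at $i$, and $R>0$. Say that $X\in O$ \emph{returns} if there is $g\in G$ such that
\begin{itemize}
\item $g^{-1}X\in O$ and $d(i,gi)>R$;
\item $f_X<C'+2$ on $[i,gi]$;
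\item the directions of $gi$ and of $g^{-1}i$ at $i$ lie in $I$.
\end{itemize}
This is an open condition on $X$. Let $O'$ be the Borel set of points of $O$ that do not return, and suppose that $\mu(O')>0$.

Let $I'$ be the open middle half of $I$. Let $\mathcal B_T$ be the set of pairs $(X,g)\in O'\times G$ such that $T<d(i,gi)<T+1$, the direction of $gi$ lies in $I'$, and $f_X<C'+1$ on $[i,gi]$. Let $m_G$ be the Haar measure that projects to hyperbolic area under $g\mapsto gi$.

Fix $X\in O'$, and take finitely many rays from Step 1 with directions in $I'$. For large $T$, the open discs of radius $1/2$ about their points at time $T+\frac12$ are disjoint. Moreover, $(X,g)\in\mathcal B_T$ whenever $gi$ lies in one of these discs. So the measure of the fibre of $\mathcal B_T$ over $X$ tends to infinity. By Fatou's lemma, $(\mu\times m_G)(\mathcal B_T)\to\infty$.

The map $(X,g)\mapsto(g^{-1}X,g)$ preserves $\mu\times m_G$. Hence, for large $T$, there is $Y$ for which $\{g:(gY,g)\in\mathcal B_T\}$ has measure as large as we wish. Since $m_G$ is invariant under inversion, this set contains $g_1,g_2$ with $d(g_1^{-1}i,g_2^{-1}i)$ as large as we wish.

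Put $X=g_1Y$ and $g=g_1g_2^{-1}$. Then $X$ and $g^{-1}X=g_2Y$ belong to $O'$, and $d(i,gi)=d(g_1^{-1}i,g_2^{-1}i)$ is large. Consider the triangle with vertices $i$, $gi$ and $g_1i=gg_2i$. The lengths of its sides $[i,g_1i]$ and $g[i,g_2i]$ differ by at most $1$. On both sides $f_X<C'+1$, because $f_X\circ g=f_{g_2Y}$. By (G1), $f_X<C'+2$ on $[i,gi]$. By (G2), the directions of $gi$ and $g^{-1}i$ are close to those of $g_1i$ and $g_2i$, so they lie in $I$. Thus $X$ returns, which is a contradiction.

\medskip\noindent\textbf{Step 3: All base points.}
Let $O$ run over a countable base, $I$ over the arcs with rational centres, and $R$ over the integers. By continuity, (R3) holds at $i$ as soon as $g^{-1}X$ is close enough to $X$. So, for almost every $X$, Definition~\ref{rec} is satisfied at $z=i$ with the bound $C'+2$, even for arcs of length $\pi/4$.

By the invariance of $\mu$, for almost every $X$ the same holds at every point of the dense set $\SL_2(\mathbb Q)i$. Given any $z$ with $f_X(z)<C$ and an arc of length $\pi/2$ at $z$, apply this at a point $z'$ of the dense set very close to $z$. Use the middle half of the arc, transported to $z'$, and a smaller $\vep$. The element obtained satisfies (R1)--(R3) at $z$, with $\Phi(C)=C'+3$.
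\end{proof}

\subsection{Lines of exact height}

Several nearly parallel saddle connections can be short at the same time, so the corresponding horoballs overlap. The next lemma will reduce them to a finite list.

Fix $X_0\in\mathcal H$ having horizontal saddle connections. Let $e_1,\dots,e_k$ be all of them, oriented to the right. In a period chart around $X_0$ they persist as saddle connections, with holonomy vectors $v_1(X),\dots,v_k(X)$.

\begin{lemma}\label{cone}
For every $R$ there are $\eta>0$ and a neighbourhood of $X_0$ with the following property. If $X$ lies in this neighbourhood and $(p,q)$ is a holonomy vector of $X$ with $0\le p\le R$ and $|q|\le\eta$, then $(p,q)=\sum_jn_jv_j(X)$ for some integers $n_j\ge0$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples on surfaces $X_n\to X_0$ with $q_n\to0$. Their lengths are bounded above and below. Transport them to $X_0$ by maps that are affine on the triangles of a fixed triangulation by saddle connections. The derivatives of these maps tend to the identity.

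We get paths between singularities whose velocities converge uniformly to $(1,0)$. A subsequence converges uniformly to a concatenation of some of the $e_j$. For large $n$ the path is homotopic to this concatenation, relative to its endpoints. Holonomy depends only on the relative homology class, so we have a contradiction.
\end{proof}

\begin{proposition}\label{lines}
For every $C_0$ there are $C_1$ and $h_1$ such that, if $f_X(i)\le C_0$ and $h\ge h_1$, then $i$ has an $(h,C_1)$-line for $f_X$.
\end{proposition}

\begin{proof}
By compactness, it suffices to treat all $X$ in a neighbourhood of a given $X_0$. The statement is invariant under rotations, so we may assume that $X_0$ has horizontal saddle connections. Rotate $X$ slightly so that the vector of greatest slope among the $v_j(X)$ becomes horizontal. After relabelling, we have
$$v_j=(p_j,-q_j),\quad q_j\ge0,\quad q_1=0,\quad B^{-1}\le p_j\le B,\quad\sys_X(i)\ge B^{-1},$$
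where $B\ge1$ depends only on $X_0$. The neighbourhood will be shrunk in Step 4, without changing $B$. Put $T=e^h$, which we take large in terms of $X_0$.

\medskip\noindent\textbf{Step 1: A family of geodesics.}
For $x\ge0$ put $a_j=p_j+q_jx\ge B^{-1}$. For $y>x$,
$$Q_{x,y}(v_j)=\frac{a_j^2}{y-x}+a_jq_j,$$
which decreases in $y$. So $\min_jQ_{x,y}(v_j)=1/T$ exactly when $y$ equals
$$\varphi(x)=x+T\min_jm_j(x),\qquad m_j=\frac{a_j^2}{1-Ta_jq_j}.$$
Here $m_j=\infty$ if the denominator is not positive. Since $m_1=p_1^2$, we have $B^{-2}\le\min_jm_j\le B^2$. The derivative of $x+Tm_j(x)$ is $(m_j/a_j^2)^2$. Therefore
\begin{equation}\label{eq:phi}
B^{-2}T\le\varphi(x)-x\le B^2T,
\end{equation}
and the difference quotients of $\varphi$ lie in $[1,B^8]$.

\medskip\noindent\textbf{Step 2: Choice of the parameter.}
Let $\delta\in(0,1)$, to be fixed in terms of $B$, and assume $\delta T\ge2$. Put $I=[0,\delta T]$. Since $0\in I$, Theorem~\ref{MW} gives $\rho_1=\rho_1(B)$ such that $\sys_X(x+i)\ge\rho_1$ on at least two thirds of $I$. Note that $\rho_1$ does not depend on $\delta$.

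The interval $\varphi(I)$ has length at least $\delta T$ and lies in $[0,(1+B^2)T]$. For a holonomy vector $v=(p,q)$, let $m=\max_{y\in\varphi(I)}|v|_{y+i}$. Then $|q|\le2m/(\delta T)\le m$ and $|p|\le m(1+2(1+B^2)/\delta)$. As $|v|\ge B^{-1}$, the number $m$ is bounded below in terms of $B$ and $\delta$. Theorem~\ref{MW} and Step 1 now give $\rho_2=\rho_2(B,\delta)$ such that $\sys_X(\varphi(x)+i)\ge\rho_2$ on at least two thirds of $I$.

Choose $x_0\in I$ with both properties, and apply Lemma~\ref{tworays} on $[x_0,x_0+1]$. We get $x\in[0,\delta T+1]$, $y=\varphi(x)$ and $\rho=\rho(B,\delta)$ such that $\sys_X(x+i)\ge\rho_1/2$ and
\begin{equation}\label{eq:low}
\sys_X(x+is)\ge\rho,\qquad\sys_X(y+is)\ge\rho\qquad(0<s\le1).
\end{equation}
Let $c$ be the geodesic from $x$ to $y$. It is asymptotic to these two vertical rays, so (L2) holds with $C_1=1+\log(2/\rho^2)$.

\medskip\noindent\textbf{Step 3: Proof of (L3).}
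The segment $[i,x+i]$ has length at most $2\log(1+x)\le2\log(2\delta T)$. At both of its endpoints, $f_X$ is at most a constant $C(B)$. Hence $f_X\le C(B)+\log(2\delta)+h$ on this segment. Fix $\delta$ so that this bound is at most $h-\Delta-3$. For large $h$ the same bound holds on the vertical ray from $x+i$ to $x$, by \eqref{eq:low}. Now (L3) follows from (G1).

\medskip\noindent\textbf{Step 4: Proof of (L1).}
By \eqref{eq:Q} and Step 1, we have to exclude a holonomy vector $v=(p,q)$ with $Q_{x,y}(v)<1/T$. We may assume $p\ge0$. Put $a=p-qx$ and $a'=p-qy$. By \eqref{eq:phi},
\begin{equation}\label{eq:aa}
|aa'|<B^2,\qquad|a|+|a'|\ge|q|T/B^2.
\end{equation}
By \eqref{eq:low} we have $a^2/s+q^2s\ge\rho^2$ for $0<s\le1$, and the same holds for $a'$.

Suppose first that $|q|\ge\rho/2$. Taking $s=\rho^2/(4q^2)$ gives $|a|,|a'|\ge\rho^2/(4|q|)$. The larger of these two numbers is at least $|q|T/(2B^2)$. So $|aa'|\ge\rho^2T/(8B^2)$, which contradicts \eqref{eq:aa} for large $T$.

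Thus $|q|<\rho/2$, and taking $s=1$ gives $|a|,|a'|\ge\rho/2$. By \eqref{eq:aa}, both are then at most $2B^2/\rho$. Since $x\le2T$, we obtain
$$|q|\le\frac{4B^4}{\rho T},\qquad p\le|a|+|q|x\le\frac{10B^4}{\rho}=:R.$$
The number $R$ depends only on $B$. Shrink the neighbourhood of $X_0$ and increase $T$ so that Lemma~\ref{cone} applies. Then $v=\sum_jn_jv_j$ with integers $n_j\ge0$, not all zero. The linear forms $p-qx$ and $p-qy$ are both positive on every $v_j$. Hence $Q_{x,y}(v)\ge\min_jQ_{x,y}(v_j)=1/T$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{C}}

For any $X$ and all small $s$, the hypothesis of Theorem~\ref{MW} holds with $I=[0,1]$ and $\rho=\rho_0$. So there is $C_0>0$, depending only on $\mathcal H$, such that $\{f_X<C_0\}$ is non-empty for every $X$.

Take $C_1\ge C_0$ and $h_1$ from Proposition~\ref{lines}. Since $f_X\circ g=f_{g^{-1}X}$, every point of $\{f_X<C_0\}$ has an $(h,C_1)$-line for every $h\ge h_1$. With $\Phi$ from Proposition~\ref{recC}, define $L_0$ by
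$$\log L_0=\max\{h_1,\ \Phi(C_1+1)+\Delta,\ C_1+1+\Delta\}.$$
For $\mu$-almost every $X$, the function $f_X$ is $G$-recurrent with modulus $\Phi$. For such $X$ and every $h\ge\log L_0$, Proposition~\ref{crit} gives a ray along which $\limsup f_X=h$. Thus $L(r_\theta X)=e^h$ for some $\theta$, which proves the second assertion.

Every invariant locus contains an orbit closure, and hence carries a $G$-invariant probability measure. The first assertion follows. \qed

\section{Applications}\label{s:app}

\subsection{Surfaces with hyperbolic cusps}

\begin{corollary}
There is an absolute constant $h_0$ such that $[h_0,\infty)\subset\Lspec(M,e)$ for every cusp of every finite-area hyperbolic surface. Moreover, every complete finite-area surface with $K<0$ whose curvature is constant outside a compact set has a Hall ray at each cusp.
\end{corollary}

\begin{proof}
The first assertion is Theorem~\ref{A} with $b=1$. For the second, rescale the metric so that $K\le-1$ and apply Theorem~\ref{A}.
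\end{proof}

In particular, each surface $N_n$ of Section~\ref{s:B} has a Hall ray, although their limit does not.

\subsection{Loci without Veech surfaces}

Let $\mathfrak d>5$ be a non-square discriminant. The area-one eigenforms for real multiplication of discriminant $\mathfrak d$ form an invariant locus in the genus two stratum $\mathcal H(1,1)$ \cite{Mc07}. This locus contains no Veech surface, because the regular decagon generates the only primitive Teichm\"uller curve in that stratum \cite{Mc06}. So the results of \cite{HMU,AMU16} do not apply to it. Theorem~\ref{C} gives the following.

\begin{corollary}
The Lagrange spectra of all these eigenform loci, and of all Veech surfaces in $\mathcal H(1,1)$, contain a common half-line.
\end{corollary}

\section*{Summary of notation}

\begin{center}
\begin{tabularx}{\linewidth}{p{3cm} X}
\hline
\textbf{Symbol}&\textbf{Meaning}\\
\hline
$\Lspec,\ \Mspec$&Lagrange and Markov spectra\\
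$D,\ f,\ \Gamma$&Hadamard surface, height function, group of isometries\\
$\Delta,\ \Phi$&shadowing constant, modulus of recurrence\\
$c_\sigma,\ J,\ u$&rays of a fan, their Jacobi field, its logarithmic derivative\\
$\sigma_H,\ s_H$&centre and size of the shadow of the horoball $H$\\
$\mathcal U,\ \Pi,\ E_\ell$&geodesics that go higher in both directions, the polygon, the glued cusp\\
$f_X,\ Q_{x,y}$&height on the disc of $X$, the form that computes its supremum on a geodesic\\
\hline
\end{tabularx}
\end{center}

\end{document}
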